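# Bronowski's conjecture for smooth varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bronowski asserted in 1933 that an $n$-fold $X\subset\mathbb P^{hn+h-1}$ is $h$-identifiable if and only if its projection from $h-1$ general tangent spaces is birational. We prove this for smooth varieties of every dimension when $h=2$, the classical case of varieties with one apparent double point. In the same setting we prove the generalization proposed by Ciliberto and Russo. For every $h\ge3$ we construct smooth, linearly normal counterexamples. The construction also disproves, for every $h\geq 2$, the amended conjecture of Massarenti and Mella.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset\mathbb P^N$ be an irreducible, nondegenerate projective variety of dimension $n\ge1$. It is *$h$-identifiable* if a general point of its $h$-th secant variety $\operatorname{Sec}_hX$ lies on exactly one $(h-1)$-plane spanned by $h$ points of $X$. A $2$-identifiable $n$-fold in $\mathbb P^{2n+1}$ is said to have *one apparent double point*. A *general $k$-tangential projection* is the projection of $X$ from the span of $k$ general tangent spaces.

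**Bronowski's conjecture** [Br]. *If $N=hn+h-1$, then $X$ is $h$-identifiable if and only if a general $(h-1)$-tangential projection $X\dashrightarrow\mathbb P^n$ is birational.*

### Previous results

The "only if" part was proved by Ciliberto, Mella and Russo for $h=2$ [CMR, Corollary 4.2], and by Ciliberto and Russo in general [CR1, Corollary 4.5].

The converse is known for curves [CK], for smooth surfaces [CR1], and, when $h=2$, for smooth linearly normal threefolds [CMR]; see the summary in [MM]. For $h=2$ and arbitrary $n$, Ciliberto and Russo [CR2] proved it for normal, geometrically linearly normal varieties whose tangential projection sends the exceptional divisor over the point of tangency onto a hyperplane.

The *generalized conjecture* [CR1, Remark 4.6] allows any $N$. It says that if a general $(h-1)$-tangential projection is birational onto a variety of minimal degree, then $X$ is $h$-identifiable and $\deg\operatorname{Sec}_hX=\binom{c+h}{h}$, where $c=\operatorname{codim}\operatorname{Sec}_hX$. Choe and Kwak [CK] proved the degree statement. They proved identifiability for curves, and when $\dim\operatorname{Sec}_{h+1}X=(h+1)n+h$.

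Massarenti and Mella [MM] showed that secant varieties of rational normal curves violate both conjectures. These examples are singular and have degenerate Gauss map. They therefore proposed an *amended conjecture* [MM, Conjecture 1.4]: a variety with nondegenerate Gauss map is $h$-identifiable if and only if a general $(h-1)$-tangential projection is birational onto its image. They proved it when $\dim\operatorname{Sec}_{h+1}X=(h+1)n+h$.

### New results

Our positive results hold for smooth varieties, and more generally under the following condition.

> $(*)$ The set of pairs $(x,\xi)$, with $x\in\operatorname{Sing}X$ and $\xi$ in the Zariski tangent space of $X$ at $x$, has dimension less than $2n$.

For instance, $(*)$ allows normal hypersurface singularities, and isolated singularities of embedding dimension less than $2n$.

**Theorem A.** *Let $X\subset\mathbb P^{2n+1}$ be smooth, or satisfy $(*)$. Then $X$ has one apparent double point if and only if its projection from a general tangent space is birational onto $\mathbb P^n$.*

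**Theorem B.** *Let $X\subset\mathbb P^{2n+1+c}$, $c\geq 0$, be smooth, or satisfy $(*)$. Suppose that its projection from a general tangent space is birational onto a variety of minimal degree. Then $X$ is $2$-identifiable, and $\operatorname{Sec}_2X$ has codimension $c$ and degree $\binom{c+2}{2}$.*

**Theorem C.** *Let $h\ge2$, $n\ge4$ and $N\ge hn+h-1$. There is an irreducible nondegenerate $n$-fold $X\subset\mathbb P^N$ such that:*

1. *a general $(h-1)$-tangential projection is birational onto its image;*
2. *a general point of $\operatorname{Sec}_hX$ lies on exactly $(2h-1)!!=1\cdot3\cdots(2h-1)$ planes of dimension $h-1$ spanned by points of $X$;*
3. *the Gauss map of $X$ is birational onto its image;*
4. *if $(h-2)(n-3)\ge2$, then $X$ is smooth and linearly normal.*

Thus, **for $h\ge 2$, Bronowski's conjecture holds for all smooth varieties if and only if $h=2$**. The same is true of the generalized conjecture. The amended conjecture is false for every $h\ge2$.

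For Bronowski's conjecture on smooth varieties, the only pairs $(n,h)$ left undecided are $(3,h)$ with $h\ge3$, and $(4,3)$.

### Method

One step of the proof uses a one-point calculation like that by which Trépreau [Tr] characterizes Veronese varieties. One writes the germ of $X$ as a graph $s\mapsto Q(s)+C(s)+\cdots$, with $Q$ quadratic and $C$ cubic, and restricts it to curves $s=tv+t^2a+\cdots$. A projective condition on these curves then becomes a linear relation, depending polynomially on the direction $v$:

$$dQ_v(a)+C(v)=\mu\,Q(v).\tag{1}$$

This is the first instance of the relations in [Tr, §3.4]. Trépreau deduces rigidity from their solvability.

We use the *unsolvability* of (1). The same relation governs the ramification of two maps: the tangential projection along the exceptional divisor, and the secant map along the divisor of tangent lines. Birationality of the first map therefore excludes this ramification of the second. A first-order argument at two distinct points handles all other divisors, and Theorem A follows because projective space is simply connected.

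Theorem B needs an additional argument about covers branched along quadrics. Theorem C combines the example of [MM] with a determinantal version of a construction of Verra [CR2, §3].

## 2. Ramification of the secant map

Write $\mathbb P^N=\mathbb P(V)$. Let $\hat X\subset V$ be the cone over $X$, and let $\hat X^\circ$ be the cone over $X_{\rm reg}$ with the origin removed. For $x\in X_{\rm reg}$, let $\hat T_x\subset V$ be the affine tangent space. The projection $\tau_x$ from the tangent space at $x$ is induced by the map

$$\hat\tau_x:\hat X^\circ\to V/\hat T_x .$$

Let $\sigma:\hat X^\circ\times\hat X^\circ\to V$ be addition. For $x=[v]$ and $y=[w]$ we have

$$\ker (d\hat\tau_x)_w=\hat T_x\cap\hat T_y,\qquad \ker d\sigma_{(v,w)}=\{(\xi,-\xi):\xi\in\hat T_x\cap\hat T_y\}.\tag{2}$$

In particular, if the general $\tau_x$ is generically finite, then $\Sigma=\operatorname{Sec}_2X$ has dimension $2n+1$. This is Terracini's lemma.

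Put

$$\bar I=\{(\zeta,p)\in\operatorname{Hilb}^2(X)\times\mathbb P^N:\ p\in\langle\zeta\rangle\},$$

and let $\pi:\bar I\to\mathbb P^N$ be the projection, which is proper. Let $I\subset\bar I$ be the open subset lying over $\operatorname{Hilb}^2(X_{\rm reg})$. It is smooth and irreducible of dimension $2n+1$. The nonreduced $\zeta$ define a prime divisor $I_\partial\subset I$.

We say that a prime divisor is *contracted* by a map if the restriction of the map to it is not generically finite.

**Lemma 2.1.** *Let $\phi:M\dashrightarrow M'$ be birational, with $M$ smooth and $M'$ nonsingular in codimension one. Let $D\subset M$ be a prime divisor at whose generic point $\phi$ is defined. If $D$ is not contracted, then $\phi$ is a local isomorphism at a general point of $D$.*

*Proof.* The local ring of $M'$ along $\overline{\phi(D)}$ is a discrete valuation ring. It is dominated by $\mathcal O_{M,D}$ and has the same fraction field, so the two rings are equal. ∎

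**Proposition 2.2.** *Suppose that, for general $x$, the map $\tau_x$ is birational onto a normal variety. Let $R\subset I$ be a prime divisor not contracted by $\pi$. Then $d\pi$ is injective at a general point of $R$.*

*Proof.* **Case 1: $R=I_\partial$.** Fix a general $x\in X$. In suitable affine coordinates centred at $x$, the variety is a graph

$$s\mapsto(s,f(s))\in\mathbb C^n\times\mathbb C^{N-n},\qquad f(s)=Q(s)+C(s)+O(|s|^4),$$

where $Q$ and $C$ are homogeneous of degrees $2$ and $3$. For a direction $v=(1,v_2,\dots,v_n)$, define

$$\Theta_v:\mathbb C^n\oplus\mathbb C\to\mathbb C^{N-n},\qquad\Theta_v(a,b)=dQ_v(a)+b\,C(v).$$

Note that $Q(v)=dQ_v(v/2)$. So $\Theta_v$ is injective exactly when $dQ_v$ is injective and (1) has no solution $(a,\mu)$.

*The secant map.* The subschemes $\{m+\epsilon v:\epsilon^2=u\}$ of the $s$-space give a chart $(m,v,u)$ of the Hilbert scheme. The nonreduced locus is $u=0$. Separating even and odd powers of $\epsilon$, write

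$$f(m+\epsilon v)=f_0(m,v,\epsilon^2)+\epsilon f_1(m,v,\epsilon^2).$$

With $\lambda$ a coordinate on the secant line, we get

$$\pi(m,v,u,\lambda)=(m+\lambda v,\ f_0+\lambda f_1).$$

Modulo the square of the ideal $(m_1,\dots,m_n,u)$,

$$f_0\equiv uQ(v),\qquad f_1\equiv dQ_v(m)+uC(v).$$

Hence, at $m=0$ and $u=0$,

$$d\pi(\dot m,\dot v,\dot u,\dot\lambda)=\Bigl(\dot m+\lambda\dot v+\dot\lambda v,\ \ \Theta_v\bigl(\lambda\dot m+\tfrac12\dot u\,v,\ \lambda\dot u\bigr)\Bigr).$$

For $\lambda\ne0$, the map $(\dot v,\dot\lambda)\mapsto\lambda\dot v+\dot\lambda v$ is an isomorphism onto $\mathbb C^n$. At such a point we conclude:

- $d(\pi|_{I_\partial})$ is injective if and only if $dQ_v$ is injective;
- $d\pi$ is injective if and only if $\Theta_v$ is injective.

*The tangential projection.* On the blow-up of $X$ at $x$, use the chart $s=tv$, in which the exceptional divisor is $t=0$. There

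$$\tau_x(t,v)=[\,Q(v)+tC(v)+O(t^2)\,].$$

The associated map $(\mu,t,v)\mapsto\mu\,(Q(v)+tC(v)+\cdots)$ has differential $\Theta_v(\dot v+\frac12\dot\mu\,v,\ \dot t)$ at $(1,0,v)$.

Since $I_\partial$ is not contracted and $x$ is general, $dQ_v$ is injective for general $v$. Thus $Q(v)\ne0$, and $\tau_x$ does not contract the exceptional divisor. By Lemma 2.1, $\tau_x$ is an immersion at a general point of that divisor. So $\Theta_v$ is injective for general $v$, and $d\pi$ is injective at a general point of $I_\partial$.

**Case 2: $R\ne I_\partial$.** The divisor $\{p\in\zeta\}$ is mapped into $X$, so it is contracted. A general point of $R$ therefore has the form $(\{[v],[w]\},[v+w])$, with $v,w\in\hat X^\circ$ linearly independent. Such pairs $(v,w)$, modulo simultaneous scaling, form an étale double cover of an open subset of $I$.

Thus $R$ lifts to a prime divisor $\hat R\subset\hat X^\circ\times\hat X^\circ$ which is not contracted by $\sigma$. We must show that $d\sigma$ is injective at its general point.

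Suppose not. Shrink $\hat R$ so that it is smooth and $\sigma|_{\hat R}$ is an immersion. At each $(v,w)\in\hat R$, the kernel of $d\sigma$ is then a line transverse to $\hat R$. Writing $x=[v]$ and $y=[w]$, we obtain from (2)

$$\hat T_x\cap\hat T_y=\mathbb C\xi,\qquad(\xi,-\xi)\notin T_{(v,w)}\hat R.\tag{3}$$

We claim that $(0,\xi)$ is tangent to $\hat R$ at a general point.

If $\hat R$ does not dominate the first factor, it is dense in $D\times\hat X^\circ$ for some divisor $D$. The claim then holds because $\xi\in\hat T_y$.

Otherwise, shrink $\hat R$ so that the first projection is smooth and the hypothesis on $\tau_x$ holds for every $x$ that occurs. Let $D\subset\hat X^\circ$ be the component through $w$ of the fibre of $\hat R$ over $v$. It is a smooth, locally closed hypersurface.

The map $\hat\tau_x$ is birational onto the cone over a normal projective variety, and this cone is nonsingular in codimension one. By (2) and (3), $d\hat\tau_x$ has a one-dimensional kernel at every point of $D$. By Lemma 2.1, $\hat\tau_x$ contracts $D$. So $d(\hat\tau_x|_D)$ is nowhere injective, which forces $\xi\in T_wD$. This proves the claim.

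Exchanging the two factors shows that $(\xi,0)$ is also tangent to $\hat R$ at a general point. Then $(\xi,-\xi)$ is tangent to $\hat R$, contradicting (3). ∎

**Corollary 2.3.** *Assume in addition that $X$ satisfies $(*)$. Then there is a closed set $Z\subset\mathbb P^N$ with $\dim Z\le2n-1$ such that*

$$\pi:I\setminus\pi^{-1}(Z)\to\Sigma\setminus Z$$

*is finite and unramified.*

*Proof.* The Zariski tangent space at a singular point has dimension at least $n+1$. So $(*)$ gives $\dim\operatorname{Sing}X\le n-2$, and the reduced subschemes $\zeta$ meeting $\operatorname{Sing}X$ form a family of dimension at most $2n-2$. By $(*)$, so do the nonreduced ones. Hence $\dim(\bar I\setminus I)\le2n-1$.

By (2), the locus in $I$ where $d\pi$ is not injective is a proper closed subset. By Proposition 2.2, its divisorial components are contracted. Let $Z$ be the union of $\pi(\bar I\setminus I)$ and the closure of the image of this locus. Over the complement of $Z$, the map is proper and unramified, hence finite. ∎

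## 3. Proof of Theorem A

One implication is [CR1, Corollary 4.5]. For the other, suppose that the general $\tau_x$ is birational onto $\mathbb P^n$. Then $\Sigma=\mathbb P^{2n+1}$.

By Corollary 2.3, the irreducible variety $I\setminus\pi^{-1}(Z)$ is a finite étale cover of $\mathbb P^{2n+1}\setminus Z$. The latter is simply connected, because $Z$ has codimension at least two. So the cover has degree one, and a general point lies on exactly one secant line. ∎

## 4. Proof of Theorem B

We will project $X$ to $\mathbb P^{2n+1}$ from $c$ of its points. The image need not satisfy $(*)$, but we will see that its secant map can only branch along quadrics. We treat this situation first.

**Proposition 4.1.** *Let $Y\subset\mathbb P=\mathbb P^{2n+1}$ be an irreducible nondegenerate $n$-fold, with arbitrary singularities, whose general tangential projection is birational onto $\mathbb P^n$. Let $K$ be the function field of the variety of pairs $(\{x,y\},p)$, with $x,y\in Y$ distinct and $p\in\langle x,y\rangle$.*

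*Suppose that every component of the branch divisor of the normalization of $\mathbb P$ in $K$ is a quadric containing $Y$. Then $K=\mathbb C(\mathbb P)$.*

*Proof.* Let $\Delta_1,\dots,\Delta_k$ be the components of the branch divisor. By purity of the branch locus, the normalization is étale outside them. If $k=0$ we are done, so assume $k\ge1$. In this proof, $\hat T_x$ and $\tau_x$ refer to $Y$.

We use the following elementary fact twice.

> $(\dagger)$ If a holomorphic map is injective on a compact set and is a local isomorphism at each point of that set, then it maps a neighbourhood of the set isomorphically onto a neighbourhood of its image.

**Step 1: the quadrics are pairwise transverse at a general point of $Y$.** Let $b_i$ be the symmetric bilinear form of $\Delta_i$. Since $Y$ is nondegenerate, $b_i(v,w)\ne0$ for general $v,w\in\hat Y$. In particular, $\Delta_i$ is smooth at a general point of $Y$.

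Suppose that $b_i(v,\cdot)=\lambda(v)\,b_j(v,\cdot)$ for general $v\in\hat Y$. By symmetry, $(\lambda(v)-\lambda(w))\,b_j(v,w)=0$. So $\lambda$ is constant, $b_i=\lambda b_j$, and $i=j$.

Let $Y_0\subset Y_{\rm reg}$ be a dense open set along which the $\Delta_i$ are smooth and have pairwise distinct tangent hyperplanes. Let $P$ be the blow-up of $\mathbb P\setminus(Y\setminus Y_0)$ along $Y_0$. Its exceptional divisor $E$ has fibres

$$E_x=\mathbb P(\mathbb C^{2n+2}/\hat T_x)\cong\mathbb P^n.$$

Each strict transform $\tilde\Delta_i$ is smooth near $E$ and transverse to $E$. They cut distinct hyperplanes on every $E_x$. Let $E^0\subset E$ be the set of points lying on at most one $\tilde\Delta_i$. Then $E_x\setminus E^0$ has codimension at least two in $E_x$.

Let $\nu:P'\to P$ be the normalization of $P$ in $K$. It is finite, and étale outside $E\cup\bigcup_i\tilde\Delta_i$.

**Step 2: a distinguished sheet over $E$.** Consider the unordered pairs $\{x,y\}\subset Y_0$ such that $\hat T_x\cap\hat T_y=0$ and the line $\langle x,y\rangle$ lies in no $\Delta_i$. They form a dense open set of pairs. Such a line meets each $\Delta_i$ transversally, at $x$ and $y$ only.

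Let $J$ be the $\mathbb P^1$-bundle formed by these lines, and let $D\subset J$ be the divisor $\{p\in\{x,y\}\}$. We identify $D$ with a set of ordered pairs $(x,y)$ by requiring $p=x$. By (2), the map $J\to\mathbb P$ is étale off $D$.

Near a point of $D$, use local coordinates $(x,y,t)$ on $J$ with $D=\{t=0\}$. Use local coordinates $(\alpha,\beta)$ on $\mathbb P$ with $Y=\{\beta=0\}$. The map takes the form

$$\alpha=\alpha(x)+O(t),\qquad\beta=t\,\beta_1(x,y)+O(t^2),$$

where $\beta_1(x,y)\ne0$ represents $\tau_x(y)\in E_x$. So it lifts to a morphism $j:J\to P$ with

$$j^*E=D,\qquad j|_D(x,y)=(x,\tau_x(y)).$$

The map $j|_D:D\to E$ is étale by (2), so $j$ is étale. By hypothesis, $j|_D$ is also birational.

By Zariski's Main Theorem, $J$ is an open subset of $P'$. Let $E'$ be the closure of $D$ in $P'$. The map $E'\to E$ is finite and birational, and $E$ is smooth. Hence it is an isomorphism.

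**Step 3: $\nu$ is a local isomorphism at every point of $E'$ over $E^0$.** Around a point of $E^0$, choose a polydisc $\mathcal N$ in which $E=\{z_1=0\}$ and such that $\nu$ is étale over $\mathcal N^*=\{z_1z_2\ne0\}$.

Let $\mathcal N'$ be the connected component of $\nu^{-1}(\mathcal N)$ containing $E'\cap\nu^{-1}(\mathcal N)\cong E\cap\mathcal N$. Since $\mathcal N'$ is normal, it restricts to a connected covering of $\mathcal N^*$.

The set $E'\setminus D$ is a proper closed subvariety of $E'$. So we can choose a circle

$$\{z_1=0,\ |z_2|=r,\ z_i=\text{const for }i\ge3\}\subset\mathcal N$$

whose lift to $E'$ lies in $D$. By $(\dagger)$, the map $\mathcal N'\to\mathcal N$ has a section near this circle. In particular it has a section over a torus $\{|z_1|=\delta,\ |z_2|=r,\ z_i=\text{const}\}$.

This torus is a deformation retract of $\mathcal N^*$, so the covering has degree one. Thus $\mathcal N'\to\mathcal N$ is finite and bimeromorphic onto a manifold, and is therefore an isomorphism.

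**Step 4: lifting lines.** Fix a pair $x=[v]$, $y=[w]$ as in Step 2. The strict transform $\tilde\ell\subset P$ of $\langle x,y\rangle$ meets $E$ at $\tau_x(y)\in E_x$ and $\tau_y(x)\in E_y$. By transversality, these two points lie on no $\tilde\Delta_i$.

For general $v',w'\in\mathbb C^{2n+2}$, the line $L_x\subset E_x$ spanned by the classes of $w,v'$ therefore lies in $E^0$. So does the line $L_y\subset E_y$ spanned by the classes of $v,w'$.

The chain $\Gamma=L_x\cup\tilde\ell\cup L_y$ lifts to $P'$. Indeed, lift $\tilde\ell$ to the corresponding fibre of $J$, and lift $L_x,L_y$ to $E'$. These lifts agree at the two nodes. By Steps 2 and 3 and $(\dagger)$, the map $\nu$ has a holomorphic section over a neighbourhood $\mathcal O$ of $\Gamma$.

Consider the lines $\ell_\epsilon$ parametrized by

$$(t,\epsilon)\mapsto[\,v+\epsilon v'+t(w+\epsilon w')\,],\qquad t\in\mathbb P^1,$$

with $\epsilon$ in a small disc. The vectors $w,v'$ are independent modulo $\hat T_x$. So the ideal of $Y$ pulls back to the maximal ideal at $(0,0)$, and likewise at $(\infty,0)$. After shrinking the disc, it pulls back to the unit ideal everywhere else.

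The blow-up of these two points therefore maps to $P$, and its fibre over $\epsilon=0$ maps onto $\Gamma$. By properness, $\ell_\epsilon\subset\mathcal O\setminus E$ for small $\epsilon\ne0$. All lines close to such an $\ell_\epsilon$ also lie in $\mathcal O\setminus E$.

So the normalization of $\mathbb P$ in $K$ has a section over every line in a nonempty Euclidean open set of lines. By Bertini's theorem, the preimage of a general line is irreducible. Hence the normalization has degree one. ∎

We need the following case of a theorem of Choe and Kwak.

**Theorem 4.2** ([CK, Theorem 1.4(2)], with $q=2$). *Let $X'$ be an irreducible nondegenerate projective variety whose secant variety has codimension $c'\ge1$. If the image of a general tangential projection of $X'$ has minimal degree, then $\deg\operatorname{Sec}_2X'=\binom{c'+2}{2}$.*

*Proof of Theorem B.* By Theorem A we may assume $c\ge1$. The dimension and degree of $\Sigma$ follow from (2) and Theorem 4.2. Varieties of minimal degree are normal, so Corollary 2.3 applies. It remains to show that $\pi:I\to\Sigma$ is birational.

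Choose general points $p_1,\dots,p_c\in X$. Choose coordinates $(z,u_1,\dots,u_c)$ on $V$, with $z\in\mathbb C^{2n+2}$, such that $p_i$ is the coordinate point of $u_i$. Let $\rho$ be the projection to $[z]$, and let $Y\subset\mathbb P^{2n+1}$ be the closure of $\rho(X)$. Similarly, let $X_i\subset\mathbb P^{2n+2}$ be the closure of the image of $X$ under projection to $[z:u_i]$.

For general $x$, the $\tau_x(p_i)$ are general points of the image of $\tau_x$. Projection of a variety of minimal degree and positive codimension from a general point on it is birational onto a variety of minimal degree. Projecting successively from the points $\tau_x(p_i)$, we find:

- $X\dashrightarrow Y$ is birational, and so is the general tangential projection $Y\dashrightarrow\mathbb P^n$;
- the general tangential projection of the $n$-fold $X_i$ maps it onto a quadric hypersurface in $\mathbb P^{n+1}$.

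By (2) and Theorem 4.2, $\operatorname{Sec}_2X_i$ is a cubic hypersurface $\{F_i=0\}$. Regard $F_i$ as a symmetric trilinear form. It vanishes on all secant lines, so $F_i(v,v,w)=0$ for $v,w\in\hat X_i$. Since $X_i$ is nondegenerate, the cubic is singular along $X_i$, and in particular at the image of $p_i$. Therefore

$$F_i=u_i\,q_i(z)+g_i(z),$$

where the quadratic form $q_i=\partial F_i/\partial u_i$ vanishes on $Y$.

Moreover $q_i\ne0$. Indeed, $X_i$ and $F_i$ depend only on the $p_j$ with $j\ne i$, and the derivative of $F_i$ in the direction of a general vector of the spanning set $\hat X_i$ is nonzero. Since $Y$ is irreducible and nondegenerate, the quadric $\{q_i=0\}$ is irreducible.

Put $U=\{q_1\cdots q_c\ne0\}\subset\mathbb P^{2n+1}$. The closed subset $\Sigma\cap\rho^{-1}(U)$ of $\rho^{-1}(U)$ lies in the graph $\{u_i=-g_i/q_i\}$. It dominates $U$, because $\operatorname{Sec}_2Y=\mathbb P^{2n+1}$. So it equals the graph, and $\rho$ maps it isomorphically onto $U$.

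By Corollary 2.3, $\rho\circ\pi$ is then finite and étale over the complement in $U$ of a closed set of codimension at least two. Since $X\dashrightarrow Y$ is birational, the field $K$ attached to $Y$ in Proposition 4.1 is $\mathbb C(I)$. Every component of its branch divisor is therefore one of the quadrics $\{q_i=0\}$.

By Proposition 4.1, $\rho\circ\pi$ is birational. Hence so is $\pi:I\to\Sigma$. ∎

## 5. Proof of Theorem C

### The construction

Put

$$e=n-3\ge1,\qquad k=(h-1)e,\qquad d=N-he\ge4h-1.$$

Let $V=A\oplus W$, where $A=\mathbb C^{d+1}$ and $W=\mathbb C^{he}$. Write $\gamma_m(t)=(1,t,\dots,t^m)$ and $\gamma=\gamma_d$.

For $a\in A$, let $H(a)=(a_{i+j})_{0\le i\le2,\ 0\le j\le d-2}$ be its Hankel matrix. It has rank at most one exactly when $a$ lies on the cone over the rational normal curve. Choose a general linear map $B:V\to\operatorname{Mat}_{3\times k}$. For $v=(a,w)\in V$, set

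$$M(v)=\bigl(H(a)\mid B(v)\bigr)\in\operatorname{Mat}_{3\times r},\qquad r=d-1+k.$$

Our variety is

$$X=\{[v]\in\mathbb P(V):\operatorname{rk}M(v)\le2\}.$$

For a nonzero row vector $\lambda\in\mathbb C^3$, put

$$V_\lambda=\{v:\lambda M(v)=0\},\qquad W_\lambda=V_\lambda\cap W,\qquad A_\lambda=\{a:\lambda H(a)=0\}.$$

**Lemma 5.1.** *For general $B$ the following hold.*

(a) *For every $\lambda\ne0$, the map $v\mapsto\lambda M(v)$ is onto $\mathbb C^r$. Thus $\dim V_\lambda=e+2$.*

(b) *For general $\lambda_1,\dots,\lambda_h$, each $W_{\lambda_i}$ has dimension $e$, and $W=\bigoplus_iW_{\lambda_i}$.*

(c) *For general $t$, no nonzero $w\in W$ has all columns of $B(w)$ in $\mathbb C\gamma_2(t)^{\mathsf T}$. In particular, $M$ is injective.*

(d) *If $(h-2)e\ge2$, then $\operatorname{rk}M(v)\ge2$ for every $v\ne0$.*

*Proof.* (a) The map $a\mapsto\lambda H(a)$ is the transpose of multiplication by a nonzero polynomial. So it is surjective, and $\dim A_\lambda=2$. It remains to make $\lambda B:A_\lambda\oplus W\to\mathbb C^k$ surjective. For fixed $\lambda$, this fails for a set of maps $B$ of codimension $(he+2)-k+1=e+3$. This exceeds the dimension of the plane of $[\lambda]$.

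(b) The condition is open in $(B,\lambda_1,\dots,\lambda_h)$, so one example suffices. Write $W=(\mathbb C^h)^e$, and let $B|_W$ consist of $e$ blocks, one for each factor, of the form

$$\begin{pmatrix}w_0&\cdots&w_{h-2}\\ w_1&\cdots&w_{h-1}\\ 0&\cdots&0\end{pmatrix}.$$

For $\lambda=(t,-1,0)$ we get $W_\lambda=(\mathbb C\gamma_{h-1}(t))^e$. Now take $h$ distinct values of $t$.

(c) The matrices with columns in $\mathbb C\gamma_2(t)^{\mathsf T}$ form a subspace of codimension $2k$, and $2k\ge he=\dim W$.

(d) Suppose $v=(a,w)\ne0$ and $\operatorname{rk}M(v)\le1$. There are two cases.

- If $a=0$, then $[v]$ lies in a family of dimension $he-1$. For fixed $v$, the condition on $B$ has codimension $2k-2$.
- If $a\ne0$, then $[a]$ lies on the rational normal curve, so $[v]$ lies in a family of dimension $he+1$. The columns of $B(v)$ must lie in the column space of $H(a)$. For fixed $v$, this condition has codimension $2k$.

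Since $2k-he=(h-2)e\ge2$, neither case occurs for general $B$. ∎

### Smoothness and linear normality

By (a), the spaces $V_\lambda$ form a vector bundle $\mathcal V$ of rank $e+2$ on $\mathbb P^2$. Its projectivization

$$\tilde X=\{([\lambda],[v]):\lambda M(v)=0\}$$

is smooth and irreducible of dimension $e+3=n$, and maps onto $X$. The exact sequence

$$0\to\mathcal O_{\mathbb P^2}(-1)^r\to V^*\otimes\mathcal O_{\mathbb P^2}\to\mathcal V^*\to0$$

gives $H^0(\tilde X,\mathcal O(1))=H^0(\mathbb P^2,\mathcal V^*)=V^*$. In particular, $X$ is nondegenerate.

The scheme-theoretic fibres of $\tilde X\to\mathbb P^N$ are linear subspaces of $\mathbb P^2$. If $(h-2)e\ge2$, then by (d) each fibre is empty or a reduced point. The map is then a closed embedding, and $X$ is smooth and linearly normal. This proves part 4.

### General points and their tangent spaces

Up to scale, a general $\lambda$ equals $(st,-s-t,1)$ with $s\ne t$. Then $A_\lambda=\langle\gamma(s),\gamma(t)\rangle$. By (a) and (b), the sequence

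$$0\to W_\lambda\to V_\lambda\to A_\lambda\to0\tag{4}$$

is exact. So a general $v=(a,w)\in\hat X$ satisfies

$$a=\alpha\gamma(s)+\beta\gamma(t),\qquad s\ne t,\quad\alpha\beta\ne0.\tag{5}$$

Here $H(a)$ has rank two and determines $[\lambda]$. Hence $\tilde X\to X$ is always birational, and $\dim X=n$.

The tangent space $\hat T_{[v]}$ has dimension $e+4$ and contains $W_\lambda$. By (5), it projects onto the four-dimensional space $\langle\gamma(s),\gamma'(s),\gamma(t),\gamma'(t)\rangle\subset A$. We obtain an exact sequence

$$0\to W_\lambda\to\hat T_{[v]}\to\langle\gamma(s),\gamma'(s),\gamma(t),\gamma'(t)\rangle\to0.\tag{6}$$

Since $4h\le d+1$, Hermite interpolation shows that the right-hand spaces for $h$ general points are independent. By (b), $h$ general tangent spaces are then independent too.

### The tangential projection

Let $L$ be the sum of the affine tangent spaces at $h-1$ general points, with parameters $\lambda_i$ and $\{s_i,t_i\}$. By (6) and the independence just noted,

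$$L\cap W=W_{\lambda_1}\oplus\dots\oplus W_{\lambda_{h-1}}.$$

By (b), $L\cap W_\lambda=0$ for general $\lambda$.

Let $g(T)=\prod_{i<h}(T-s_i)(T-t_i)$. Identify $A^*$ with the polynomials of degree at most $d$, so that $\gamma(t)$ is evaluation at $t$. The four polynomials $g^2T^j$, for $0\le j\le3$, have degree at most $4h-1\le d$. They annihilate the image of $L$ in $A$. Hence, for $v$ as in (5), the class of $v$ modulo $L$ determines

$$\alpha\,g(s)^2\gamma_3(s)+\beta\,g(t)^2\gamma_3(t)\in\mathbb C^4.$$

Restrict to a dense open subset of $\hat X$ on which (5) holds, $g(s)g(t)\ne0$, and $L\cap W_\lambda=0$. The vectors $\gamma_3(\cdot)$ at any four distinct parameters are independent. So two points of this subset that are congruent modulo $L$ have the same $a$, and hence the same $\lambda$. Their difference lies in $L\cap W_\lambda=0$.

Thus $\hat X\to V/L$ is generically injective. This proves part 1.

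### The number of decompositions

The addition map $\hat X^h\to V$ is generically finite, because $h$ general tangent spaces are independent. So every decomposition $v=v_1+\dots+v_h$ of a general vector $v=(a,w)$ in its image has all its summands of the form (5). In particular,

$$a=\sum_{j=1}^{2h}\alpha_j\gamma(t_j)$$

with general $\alpha_j$ and $t_j$. This expression is unique, since $4h\le d+1$. Every decomposition of $v$ therefore determines a partition of $\{t_1,\dots,t_{2h}\}$ into pairs.

Conversely, each such partition gives a general $h$-tuple $(\lambda_1,\dots,\lambda_h)$. By (4) and (b),

$$V_{\lambda_1}\oplus\dots\oplus V_{\lambda_h}=\langle\gamma(t_1),\dots,\gamma(t_{2h})\rangle\oplus W.$$

This space contains $v$. So the partition arises from exactly one decomposition, up to order.

The image of $\langle v_1,\dots,v_h\rangle$ in $A$ recovers the partition, so different partitions give different $(h-1)$-planes. There are $(2h-1)!!$ partitions. This proves part 2.

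### The Gauss map

Let $v\in\hat X$ be general. By (6), the space $\hat T_{[v]}$ determines $\{s,t\}$, and hence $\lambda$. Differentiating $\lambda M(v)=0$ on $\tilde X$ shows that $\lambda M(\hat T_{[v]})$ is the row space of $M(v)$. So this row space is also determined by $\hat T_{[v]}$.

Since $\lambda M(v)=0$, there are unique row vectors $r_s,r_t$ with

$$M(v)=\gamma_2(s)^{\mathsf T}r_s+\gamma_2(t)^{\mathsf T}r_t.$$

Their first $d-1$ entries are $\alpha\gamma_{d-2}(s)$ and $\beta\gamma_{d-2}(t)$, which are independent. Consequently, another general vector $v'$ with the same tangent space satisfies

$$M(v')=\kappa\,\gamma_2(s)^{\mathsf T}r_s+\kappa'\,\gamma_2(t)^{\mathsf T}r_t$$

for some scalars $\kappa,\kappa'$.

Let $S_t\subset V$ be the space of vectors whose matrix $M$ has all its columns in $\mathbb C\gamma_2(t)^{\mathsf T}$. Its image in $A$ lies in $\mathbb C\gamma(t)$, and $S_t\cap W=0$ by (c). So $\dim S_t\le1$, and likewise $\dim S_s\le1$.

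If $\kappa\ne\kappa'$, then $v'-\kappa'v\in S_s$ and $v'-\kappa v\in S_t$, which gives $v\in S_s+S_t$. This is impossible, because $v$ is general in $V_\lambda$ and $\dim V_\lambda=e+2\ge3$.

Hence $\kappa=\kappa'$, and $v'=\kappa v$ because $M$ is injective. So the Gauss map is generically injective. This proves part 3 and completes the proof of Theorem C. ∎

For example, the construction gives a smooth fivefold in $\mathbb P^{17}$ with $h=3$ and $15$ decompositions. It also gives a smooth fourfold in $\mathbb P^{19}$ with $h=4$ and $105$ decompositions. Both are counterexamples to Bronowski's original statement.
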